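\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\rot}{\operatorname{rot}}

\begin{document}

\title{Infinitely many exotic knot traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many knots whose $0$-traces are pairwise homeomorphic and pairwise non-diffeomorphic. These traces are Stein fillings of one contact 3-manifold. The same construction gives infinitely many knots which share a $0$-trace and are linearly independent in the smooth concordance group.
\end{abstract}

\maketitle

\section{Introduction}

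The {\it $f$-trace} of a knot $K\subset S^3$ is the result of attaching an $f$-framed 2-handle to $B^4$ along $K$. We write $X(K)$ for the $0$-trace. Two traces can be homeomorphic without being diffeomorphic. Akbulut \cite{A} found the first such pair, and Yasui \cite{Y} found infinitely many pairs for each framing. Further pairs appear in \cite{HMP} and \cite{RW}.

If $L$ is a Legendrian knot in $(S^3,\xi_{st})$, then its $(tb(L)-1)$-trace has a Stein structure. It is called the {\it Stein trace} of $L$, and it fills the Legendrian surgery on $L$. Infinitely many knots can have the same $0$-surgery \cite{Os} or the same $0$-trace \cite{AJOT}, and infinitely many Legendrian knots can have the same Stein trace \cite{CEK}.

Infinite exotic families of small 4-manifolds are also known. They include Gompf's nuclei \cite{G1} and the Stein fillings of Akbulut and Yasui \cite{AY}, both with $b_2=2$, and the contractible manifolds obtained from infinite order corks \cite{AR,G3}. Such corks can be Stein, by recent work of Teng \cite{Te}. As far as we know, all earlier infinite exotic families use more than one handle besides the 0-handle, and the following question has remained open.

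\begin{question}\label{q}
Are there infinitely many knot traces which are pairwise homeomorphic and pairwise non-diffeomorphic?
\end{question}

We show that the answer is yes, even among Stein traces with a fixed contact boundary.

\begin{theorem}\label{thm1}
There are a closed hyperbolic 3-manifold $Y$, a contact structure $\xi$ on $Y$, and Legendrian knots $L_1,L_2,\dots$ in $(S^3,\xi_{st})$ with $tb(L_i)=1$ such that
\begin{enumerate}
\item the Legendrian surgery on each $L_i$ is contactomorphic to $(Y,\xi)$;
\item the traces $X(L_i)$ are pairwise homeomorphic;
\item no two of the $X(L_i)$ are diffeomorphic, with either orientation.
\end{enumerate}
Infinitely many different manifolds $Y$ occur.
\end{theorem}

A handlebody with only one handle is a ball, so the next statement is optimal.

\begin{corollary}
There is a compact 4-manifold with infinitely many non-diffeomorphic smooth structures, each having a handle decomposition with exactly two handles.
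\end{corollary}

The method comes from Li and Tange \cite{LT}. To compare two Stein manifolds with the same boundary, they attach the same 2-handle to both. One union is simplified by canceling the new handle against a 1-handle and is seen to be Stein. The other contains a sphere which the adjunction inequality forbids. We apply both steps to the infinitely many ways in which $T^2\times D^2$ fills $T^3$. Two 2-handles cancel the 1-handles for all of these fillings at once, and leave knot traces. A third 2-handle then tells the traces apart. Regluing $T^2\times D^2$ and applying the adjunction inequality is also the mechanism of \cite{AY}. The use of a hyperbolic boundary to remove the dependence on markings is taken from \cite{AR}.

Our second result concerns concordance. Akbulut and Kirby conjectured that knots with the same $0$-surgery are concordant \cite[Problem 1.19]{K}. Abe and Tagami \cite{AT} showed that this contradicts the slice-ribbon conjecture. Yasui \cite{Y} then gave pairs which disprove it, and Miller and Piccirillo \cite{MiP} gave non-concordant pairs with the same $0$-trace. We know of no earlier proof that one $0$-surgery can come from infinitely many concordance classes.

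\begin{theorem}\label{thm2}
There are infinitely many knots whose $0$-traces are all diffeomorphic and which are linearly independent in the smooth concordance group.
\end{theorem}

The knots come from the same construction. They are distinguished by definite cobordisms from their double branched covers to Brieskorn spheres, following Hedden and Kirk \cite{HK} and Nozaki, Sato and Taniguchi \cite{NST}.

Both theorems concern framing zero, and our argument does not reach the other framings.

\begin{question}
For $f\neq0$, is there an infinite family of pairwise exotic $f$-traces?
\end{question}

\section{Preliminaries}

\subsection{}\label{ss:weinstein}
We use Weinstein handles as in \cite{CE}. A Weinstein 2-handle is attached along a Legendrian knot, with framing one less than the contact framing. Every Weinstein domain has a Stein structure with the same first Chern class and the same contact boundary. A Weinstein homotopy does not change the contactomorphism type of the boundary.

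\begin{theorem}[{\cite[Chapter 12]{CE}}]\label{cancel}
Let $W$ be a Weinstein cobordism.
\begin{enumerate}
\item If no trajectory of the Liouville field joins two critical points, then the critical values can be reordered arbitrarily without changing the Liouville field.
\item Suppose $W$ has exactly two critical points, of consecutive indices. If they are joined by a unique trajectory, along which the stable and unstable manifolds meet transversally, then both can be removed by a Weinstein homotopy fixed near $\partial W$.
\end{enumerate}
\end{theorem}

\subsection{}\label{ss:c1}
Let $W$ be a 4-dimensional Weinstein domain whose canonical bundle is trivialized. This trivializes the contact planes on $\partial W$, so oriented Legendrian knots in $\partial W$ have rotation numbers. Let $Z$ be obtained from $W$ by attaching Weinstein 2-handles along $\ell_1,\dots,\ell_k$. If a class $S\in H_2(Z)$ runs algebraically $u_i$ times over the $i$-th handle, then
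\begin{equation}\label{c1}
\langle c_1(Z),S\rangle=\sum_i u_i\rot(\ell_i).
\end{equation}
See \cite[Section 2]{G2}. We need the adjunction inequality only for spheres.

\begin{theorem}[\cite{LM}]\label{adj}
If $S$ is a smoothly embedded sphere in a Stein domain $Z$ of real dimension four and $[S]\ne0$, then $[S]^2+|\langle c_1(Z),[S]\rangle|\le-2$.
\end{theorem}

\subsection{}
The following case of Boyer's classification is stated in \cite[Section 3]{MaP}.

\begin{theorem}[\cite{Bo}]\label{boyer}
Let $h:\partial X(K)\to\partial X(K')$ be an orientation-preserving diffeomorphism. If $X(K)\cup_h-X(K')$ has even intersection form, then $h$ extends to a homeomorphism $X(K)\to X(K')$.
\end{theorem}

\subsection{}
A compact connected orientable 3-manifold is {\it excellent} if it is irreducible, boundary-irreducible, anannular and atoroidal, is not a ball, and contains a two-sided properly embedded incompressible surface.

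\begin{theorem}[{\cite[Theorem 1.1 and Lemma 2.1]{My}}]\label{myers}
Let $Q$ be a compact connected orientable 3-manifold.
\begin{enumerate}
\item If $\partial Q$ contains no sphere, then every properly embedded arc in $Q$ is homotopic, relative to its endpoints, to an arc with excellent exterior.
\item Suppose that cutting $Q$ along a connected two-sided proper surface $G$ with $\chi(G)<0$ gives an excellent manifold $Q'$. If the two copies of $G$ and the closure of their complement in $\partial Q'$ are incompressible in $Q'$, then $Q$ is excellent.
\end{enumerate}
\end{theorem}

By Thurston \cite{Th}, an excellent manifold bounded by tori has a finite volume hyperbolic interior. Its Dehn fillings are hyperbolic once finitely many slopes on each torus are excluded. As all slopes tend to infinity, their volumes converge strictly from below to its volume.

\subsection{}
A {\it negative definite cobordism from $M$ to $M'$} is a compact oriented 4-manifold with boundary $-M\sqcup M'$, with $b_1=0$ and negative definite intersection form. We allow $b_2=0$. Brieskorn spheres are oriented as singularity links.

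\begin{theorem}[\cite{NST}]\label{nst}
There is an invariant $r_0(M)\in(0,\infty]$ of oriented integral homology 3-spheres with the following properties.
\begin{enumerate}
\item If there is a negative definite cobordism from $M$ to $M'$, then $r_0(M)\le r_0(M')$.
\item $r_0(M\sharp M')\ge\min\{r_0(M),r_0(M')\}$, and $r_0(S^3)=\infty$.
\item For $k\ge1$ we have $r_0(-\Sigma(2,3,6k-1))=\frac1{24(6k-1)}$ and $r_0(\Sigma(2,3,6k-1))=\infty$.
\end{enumerate}
\end{theorem}

\section{Knot traces with a common boundary}

Let $T^2=\R^2/\Z^2$ have coordinates $(x,y)$. We regard $T^2\times D^2$ as the unit cotangent disk bundle, with Liouville form $p\,dx+q\,dy$. Its boundary $T^3$ has coordinates $(x,y,\theta)\in\R^3/\Z^3$ and contact form
$$\alpha=\cos(2\pi\theta)\,dx+\sin(2\pi\theta)\,dy.$$
Classes in $H_1(T^3)=\Z^3$ are written in these coordinates. Put $T_x=\{x=0\}$ and $T_y=\{y=0\}$.

We call a link $a\cup b\subset T^3$ {\it admissible} if
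\begin{itemize}
\item $a$ meets $T_x$ transversally in one point and is disjoint from $T_y$;
\item $b$ meets $T_y$ transversally in one point, and this point is not in $T_x$.
\end{itemize}
The number of intersections of $b$ with $T_x$ is not restricted. For a framed admissible link, let $X_{a,b}$ be $T^2\times D^2$ with 2-handles $h_a$ and $h_b$ attached along $a$ and $b$. Let $F$ be $T^2$ minus an open disk about the origin, so small that the link lies in $F\times S^1$.

\begin{lemma}\label{trace}
Let $a\cup b$ be a framed admissible link.
\begin{enumerate}
\item $(F\times D^2)\cup h_a\cup h_b$ is a 4-ball, and $X_{a,b}$ is the $0$-trace of the knot $K_{a,b}=\partial F\times\{0\}$ in its boundary.
\item If the link is Legendrian and $h_a,h_b$ are Weinstein handles, then $X_{a,b}$ is Weinstein homotopic to the Stein trace of a Legendrian knot with $tb=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
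(1) The manifold $F\times D^2$ consists of a 0-handle and two 1-handles. Their cocores are $(F\cap\{x=0\})\times D^2$ and $(F\cap\{y=0\})\times D^2$, and we call them the $x$-handle and the $y$-handle. Since $a$ misses the belt sphere of the $y$-handle, $h_a$ can be attached before the $y$-handle. It then cancels the $x$-handle, and afterwards $h_b$ cancels the $y$-handle. This gives a 4-ball.

The rest of $T^2\times D^2$ is a 2-handle attached along $\partial F\times\{0\}$. The torus $T^2\times\{0\}$ runs over it once and has square zero. So the framing is $0$.

(2) Put $f=\cos2\pi x+\cos2\pi y$. Add to the radial Liouville field a small multiple $\epsilon$ of the cotangent lift of $\nabla f$. The flow of the new Liouville field is
$$\dot x=\epsilon f_x,\qquad\dot y=\epsilon f_y,\qquad\dot p=(1-\epsilon f_{xx})p,\qquad\dot q=(1-\epsilon f_{yy})q.$$
For small $\epsilon>0$ this is a Weinstein structure on $T^2\times D^2$ with the same critical points and indices as $f$. The boundary contact structure changes by a $C^\infty$-small isotopy, which keeps the link admissible.

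The critical points are a minimum $c_0$, two saddles $c_x=(0,\frac12)$ and $c_y=(\frac12,0)$, and the index two point $c_2=(0,0)$. The unstable manifolds of $c_x$, $c_y$ and $c_2$ meet $T^3$ in $T_x\setminus T_y$, $T_y\setminus T_x$ and $T_x\cap T_y$, respectively.

Let $c_a,c_b$ be the critical points of $h_a,h_b$. By admissibility, there is a unique transverse trajectory from $c_x$ to $c_a$, and a unique one from $c_y$ to $c_b$. There is no trajectory from $c_y$ to $c_a$, and none from $c_2$ to $c_a$ or $c_b$. Repeated use of Theorem~\ref{cancel}(1) therefore puts the critical points in the order
$$c_0,\ c_x,\ c_a,\ c_y,\ c_b,\ c_2.$$
The pairs $(c_x,c_a)$ and $(c_y,c_b)$ now lie in disjoint cobordisms, and Theorem~\ref{cancel}(2) removes both. What remains is a Stein trace. Its intersection form is zero by (1), so $tb-1=0$.
\end{proof}

Next we need contactomorphisms of $T^3$ which are compatible with admissibility. Their isotopy classes are well known \cite{EP}.

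\begin{lemma}\label{twist}
For each $n\in\Z$ and $0<\delta<\frac18$ there is a diffeomorphism $\varphi_n$ of $T^3$ such that
\begin{enumerate}
\item $\varphi_n^*\alpha=\alpha$;
\item $\varphi_n$ is supported in $\{|\theta-\frac34|<\delta\}$ and changes $y$ by less than $\delta$;
\item $\varphi_n$ acts on $H_1(T^3)$ by $(i,j,k)\mapsto(i+nk,j,k)$;
\item $\varphi_n$ preserves the rotation numbers of Legendrian knots, measured against the section $\partial_\theta$ of $\ker\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho$ be a multiple of a non-negative bump function which is symmetric about $\frac34$ and supported in $\{|\theta-\frac34|<\delta'\}$, where $\delta'\le\delta$. For $\theta\in[0,1]$ put
$$g(\theta)=-\int_0^\theta\rho(u)\sin(2\pi u)\,du,\qquad h(\theta)=\int_0^\theta\rho(u)\cos(2\pi u)\,du.$$
By symmetry $h(1)=0$. We choose the multiple so that $g(1)=n$, and define
$$\varphi_n(x,y,\theta)=(x+g(\theta),\,y+h(\theta),\,\theta).$$
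Then (3) is clear, and (1) holds because $g'\cos2\pi\theta+h'\sin2\pi\theta=0$. Since $|h|\le|n|\tan2\pi\delta'$, we get (2) by taking $\delta'$ small.

Both $\partial_\theta$ and $(\varphi_n)_*\partial_\theta$ are sections of $\ker\alpha$ on which $d\theta=1$. So the linear homotopy between them never vanishes, and (4) follows.
\end{proof}

Consider the two straight circles
$$a_0=\{y=\tfrac14,\ \theta=\tfrac14\},\qquad b_0=\{x=\tfrac12,\ \theta=0\}.$$
They form an admissible Legendrian link, and both have rotation number zero.

\begin{proposition}\label{hyp}
There is an admissible Legendrian link $a\cup b$ such that
\begin{enumerate}
\item $[a]=(1,0,0)$, $[b]=(0,1,0)$, and $s=\rot(a)$ is nonzero;
\item $a$ lies near $a_0$, and $b$ meets $T_y$ at a point with $\theta=0$;
\item the Legendrian surgery $(Y,\xi)$ on $a\cup b$ is hyperbolic.
\end{enumerate}
Infinitely many different manifolds $Y$ arise in this way.
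\end{proposition}

\begin{proof}
Cut $T^3$ along $T_y$ and remove an open tubular neighborhood of $a_0$. In the resulting manifold, $b_0$ becomes a proper arc. By Theorem~\ref{myers}(1), we can replace it by a homotopic arc with excellent exterior $Q'$. We may assume that the new arc agrees with $b_0$ near its ends. It closes up to a knot $b'$ which is homotopic to $b_0$, and $a_0\cup b'$ is admissible.

The exterior of $a_0\cup b'$ is obtained from $Q'$ by identifying two once-punctured tori. These lie in a genus two component of $\partial Q'$, where their complement is an essential annulus. The other component of $\partial Q'$ is a torus. Since $\partial Q'$ is incompressible, Theorem~\ref{myers}(2) applies. Hence $a_0\cup b'$ is a hyperbolic link.

Approximate $b'$ by a Legendrian knot, keeping the Legendrian segment near $T_y$ fixed. Then stabilize each component positively $s$ times, inside small balls disjoint from $T_x\cup T_y$. The resulting link $a\cup b$ satisfies (1) and (2). Both surgery slopes tend to infinity with $s$. So $Y$ is hyperbolic for large $s$, and infinitely many volumes occur.
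\end{proof}

Fix such a link. Choose $\delta$ so small that $a$ misses $\{|\theta-\frac34|\le\delta\}$ and $b$ misses $\{|\theta-\frac34|\le\delta,\ |y|\le\delta\}$. By Lemma~\ref{twist}(2), the Legendrian link $\varphi_n(a\cup b)=a\cup\varphi_n(b)$ is admissible for every $n$. We define the Weinstein domains
$$X_n=X_{a,\varphi_n(b)},\qquad n\in\Z.$$
By Lemma~\ref{trace}, each of them is the Stein trace of a Legendrian knot with $tb=1$, up to Weinstein homotopy. The map $\varphi_n$ induces a contactomorphism $(Y,\xi)\to\partial X_n$, and we use it to identify $\partial X_n$ with $Y$.

\section{Non-diffeomorphic knot traces}

We say that a framed knot in $Y$ {\it bounds a framed disk} in $X_n$ if it bounds a smoothly embedded disk whose normal framing restricts to the given one.

\begin{proposition}\label{probe}
Let $\gamma$ be a framed knot in $Y$ which generates $H_1(Y)\cong\Z$. Then $\gamma$ bounds a framed disk in $X_n$ for only finitely many $n$.
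\end{proposition}

\begin{proof}
Isotope $\gamma$ off the surgery solid tori and make it Legendrian, so that it lies in $T^3\setminus(a\cup b)$. The degree in the $\theta$ direction vanishes on $a$, on $b$ and on their meridians. It therefore induces a surjection $H_1(Y)\to\Z$, which must be an isomorphism. So we can orient $\gamma$ with $[\gamma]=(i,j,1)$ in $H_1(T^3)$.

Let $Z_n$ be $X_n$ with a Weinstein 2-handle attached along $\gamma$. Thus $Z_n$ is the Stein domain obtained from $T^2\times D^2$ by attaching handles along $a$, $\varphi_n(b)$ and $\varphi_n(\gamma)$.

Suppose that $\gamma$ bounds a framed disk in $X_n$. The disk and the core of the new handle form a sphere $S\subset Z_n$. Its square is the difference $e$ between the framing of the handle and the given framing of $\gamma$. In particular, $e$ does not depend on $n$.

The sphere runs once over the new handle, so $[S]\ne0$. By Lemma~\ref{twist}(3), the three attaching circles represent $(1,0)$, $(0,1)$ and $(i+n,j)$ in $H_1(T^2\times D^2)$. Hence $S$ runs algebraically $-(i+n)$ times over the first handle and $-j$ times over the second.

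The section $\partial_p\wedge\partial_q$ trivializes the complex determinant of the tangent bundle of $T^2\times D^2$. On the boundary it agrees up to a constant with the wedge of the radial vector and $\partial_\theta$. So the rotation numbers in \eqref{c1} are those of Lemma~\ref{twist}(4), and
\begin{equation}\label{growth}
\langle c_1(Z_n),[S]\rangle=\rot(\gamma)-(i+n)s-j\rot(b).
\end{equation}
By Theorem~\ref{adj}, the absolute value of this number is at most $-2-e$. Since $s\neq0$, only finitely many $n$ are possible.
\end{proof}

\begin{proposition}\label{finite}
For each $m$, only finitely many of the $X_n$ are diffeomorphic to $X_m$, with either orientation.
\end{proposition}

\begin{proof}
Since $X_m$ is a $0$-trace, the cocore of its 2-handle is a framed disk whose boundary $\gamma$ generates $H_1(Y)$. A diffeomorphism $X_m\to X_n$ restricts to a diffeomorphism $g$ of $Y$, and then $g(\gamma)$ bounds a framed disk in $X_n$.

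The manifold $Y$ is hyperbolic, and it is Haken because $b_1(Y)=1$. By Mostow rigidity and Waldhausen's theorem \cite{W}, it has only finitely many isotopy classes of diffeomorphisms, of either orientation. So there are only finitely many possibilities for the framed knot $g(\gamma)$ up to isotopy. We apply Proposition~\ref{probe} to each of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Each $X_n$ is simply connected with zero intersection form, so it has a unique spin structure. This restricts to one of the two spin structures on $Y$. Choose an infinite set $I\subset\Z$ on which the restriction is constant.

For $m,n\in I$ the closed manifold $X_m\cup_Y-X_n$ is spin, so $X_m$ and $X_n$ are homeomorphic by Theorem~\ref{boyer}. By Proposition~\ref{finite}, there is an infinite subset of $I$ on which the $X_n$ are pairwise non-diffeomorphic. The corresponding Legendrian knots from Lemma~\ref{trace}(2) satisfy (1)--(3). The last assertion follows from Proposition~\ref{hyp}.
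\end{proof}

\section{Non-concordant knots with diffeomorphic traces}

In this section we work smoothly, with a different admissible link. Framings of straight circles are measured against constant vector fields. We give $a_0$ the framing $-1$ and $b_0$ the framing $0$.

Fix a small $\delta>0$. Let $\kappa:\R\to[\frac12,\frac34]$ be a non-decreasing smooth function which equals $\frac12$ for $\theta\le\frac78$ and $\frac34$ for $\theta\ge\frac{15}{16}$. The band
$$\Delta=\{(x,\kappa(\theta),\theta):\ |x-\tfrac12|\le\delta,\ -\delta\le\theta\le1+\delta\}$$
is an embedded disk in $T^3$, disjoint from $a_0$ and $T_y$. The circle $b_0$ crosses it twice in the same direction.

Let $\eta=\partial\Delta$, with framing $+1$ relative to $\Delta$. Blowing down $\eta$ returns $T^3$ and turns $b_0$ into a framed knot $b$, which has a clasp running once around the $\theta$ direction. Finally, put
$$\psi(x,y,\theta)=(x+g(\theta),\,y,\,\theta),$$
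where $g=0$ on $[0,\frac58]$ and $g=1$ on $[\frac78,1]$. The links $a_0\cup\psi^n(b)$ are admissible, and we define
$$K_n=K_{a_0,\psi^n(b)},\qquad n\in\Z.$$

\begin{lemma}\label{same}
The traces $X(K_n)$ are all diffeomorphic.
\end{lemma}

\begin{proof}
This is the usual fishtail argument; compare \cite{G4}. Let $N=(T^2\times D^2)\cup h_{a_0}$. The circle $a_0$ lies in a fiber of $\theta$ and has framing $-1$ relative to that fiber. So $\partial N$ is a torus bundle over the $\theta$-circle whose monodromy $\tau$ is a Dehn twist about $(1,0)\in H_1(T^2)$.

For $v\in H_1(T^2)$, let $t_v$ be the isotopy class of the diffeomorphism of $\partial N$ which translates the fibers over a short interval once around $v$. The map $v\mapsto t_v$ is a homomorphism. Moving the interval once around the base shows that $t_v=t_{\tau v}$. Since $\tau(0,1)-(0,1)=\pm(1,0)$, the class $t_{(1,0)}$ is trivial.

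This class is represented by $\psi$. Hence the framed knots $\psi^n(b)$ are all isotopic in $\partial N$, and the claim follows from Lemma~\ref{trace}(1).
\end{proof}

Let $\Sigma_n$ be the double cover of $S^3$ branched along $K_n$. The pair $(S^3,K_n)$ is obtained from $(\partial(F\times D^2),\partial F\times\{0\})$ by surgery on $a_0$, $b_0$ and $\psi^n(\eta)$. The double cover of $F\times D^2$ branched along $F\times\{0\}$ is again $F\times D^2$, now with $\theta\in\R/2\Z$. In it the three surgery curves lift to
\begin{itemize}
\item $a_1$ and $a_2$, at $\theta=\frac14$ and $\frac54$, with framing $-1$;
\item $b_1$ and $b_2$, at $\theta=0$ and $1$, with framing $0$;
\item $\eta_1$ and $\eta_2$, with framing $+1$.
\end{itemize}
Here $\eta_i$ bounds a lift $\Delta_i$ of $\psi^n(\Delta)$, and $\Delta_1$ is the lift with $-\delta\le\theta\le1+\delta$. Thus $\Sigma_n$ is the boundary of the manifold $P$ obtained from $F\times D^2$ by attaching 2-handles along these six curves.

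Let $M_n$ be the 3-manifold obtained from this surgery description by deleting $\eta_2$ and changing the framing of $a_1$ to $0$.

\begin{lemma}\label{cob}
$\Sigma_n$ and $M_n$ are integral homology spheres, and there is a negative definite cobordism from $\Sigma_n$ to $M_n$.
\end{lemma}

\begin{proof}
We have $H_1(P)=0$, and $H_2(P)$ has a basis $A,B,E_1,E_2$. The class $A$ is the product of a circle in $F$ with a chord of $D^2$, capped by the cores of the handles along $a_1$ and $a_2$. The class $B$ is formed in the same way from $b_1$ and $b_2$. The class $E_i$ is $\Delta_i$ capped by a core.

The two circles in $F$ meet once, and so do the two chords. So, with suitable orientations,
$$A^2=-2,\qquad A\cdot B=1,\qquad B^2=0,\qquad E_1^2=E_2^2=1.$$
All other products vanish. Indeed, each $\Delta_i$ misses $a_1$, $a_2$ and the other disk, and it is crossed once by each of $b_1$ and $b_2$, in the same direction. The form is unimodular, so $\Sigma_n$ is a homology sphere.

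Let $P'\subset P$ be obtained by omitting the handle along $\eta_2$. Then $\partial P'$ is also a homology sphere, and $P\setminus\operatorname{int}P'$ has form $\langle1\rangle$. With its orientation reversed, this is a negative definite cobordism from $\Sigma_n$ to $\partial P'$.

Now attach to $P'$ a $(-1)$-framed 2-handle along a meridian of $a_1$. Blowing down shows that the new boundary is $M_n$. The new class $E$ satisfies $E^2=-1$, $E\cdot A=1$ and $E\cdot B=E\cdot E_1=0$. So $E-B$ is orthogonal to $H_2(P')$ and has square $-1$. Hence this handle gives a cobordism from $\partial P'$ to $M_n$ with form $\langle-1\rangle$, and $M_n$ is a homology sphere. We compose the two cobordisms.
\end{proof}

\begin{lemma}\label{borr}
There is a sign $\varepsilon=\pm1$ such that $M_{\varepsilon k}=-\Sigma(2,3,6k-1)$ for all $k\geq1$.
\end{lemma}

\begin{proof}
Since $\eta_2$ has been deleted, we can push $\Delta_1$ in the $y$ direction into the torus $\{y=\frac12\}$, keeping $b_1$ and $b_2$ invariant. It is then a band which winds $n$ times in the $x$ direction while $\theta$ runs through $[\frac58,\frac78]$.

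We first remove this winding. Take $\{\frac18\le y\le\frac38,\ \frac18\le\theta\le\frac78\}$ as the tubular neighborhood of $a_1$. Because $a_1$ now has framing $0$, the circles in the $x$ direction on its boundary bound meridian disks of the surgery solid torus. Therefore the annulus $\{y=\frac12,\ \frac18\le\theta\le\frac78\}$ is the lateral boundary of a solid cylinder $D^2\times[\frac18,\frac78]$, whose interior misses all the other surgery curves.

A band which winds $n$ times around the side of a solid cylinder is isotopic, relative to its ends, to a straight band with $n$ full twists. So we may replace $\eta_1$ by the boundary of the flat rectangle
$$R_1=\{|x-\tfrac12|\le\delta,\ y=\tfrac12,\ -\delta\le\theta\le1+\delta\},$$
provided that we also perform $\frac1{\varepsilon n}$-surgery on the boundary of
$$R_2=\{|x-\tfrac12|\le2\delta,\ |y-\tfrac12|\le\delta,\ \theta=\tfrac12\}.$$
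The sign $\varepsilon$ depends only on orientation conventions.

Next slide $b_2$ over $b_1$, using a band along $\{x=\frac12,\ y=0,\ 0\le\theta\le1\}$. Then $b_2$ becomes the $0$-framed boundary of
$$R_3=\{x=\tfrac12,\ \delta\le y\le1-\delta,\ \delta\le\theta\le1\}.$$
Now $b_1$ is the only curve running over the $y$-handle, so we erase this canceling pair.

Similarly, slide $a_1$ over $a_2$, using a band along $\{x=0,\ y=\frac14,\ \frac14\le\theta\le\frac54\}$, and erase $a_2$ together with the $x$-handle. Then $a_1$ becomes the $(-1)$-framed boundary of a rectangle in $\{y=\frac14\}$. This rectangle meets $\partial R_3$ once, at $\theta=1$, and misses $\partial R_1$ and $\partial R_2$. So $a_1$ is a meridian of $\partial R_3$, and blowing it down changes the framing of $\partial R_3$ to $+1$.

The three rectangles lie in mutually perpendicular planes inside one box. The curve $\partial R_3$ pierces $R_1$ twice, $\partial R_1$ pierces $R_2$ twice, and $\partial R_2$ pierces $R_3$ twice. This is the standard model of the Borromean rings. Thus $M_{\varepsilon k}$ is surgery on the Borromean rings with coefficients $+1$, $+1$ and $\frac1k$. Blowing down the first two components gives $\frac1k$-surgery on the right-handed trefoil, which is $-\Sigma(2,3,6k-1)$.
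\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By Lemmas~\ref{cob} and \ref{borr} and Theorem~\ref{nst},
$$0<r_0(\Sigma_{\varepsilon k})\le\frac1{24(6k-1)}\qquad(k\ge1).$$
The same cobordism, read in the other direction, is a negative definite cobordism from $\Sigma(2,3,6k-1)$ to $-\Sigma_{\varepsilon k}$. Hence $r_0(-\Sigma_{\varepsilon k})=\infty$.

We can therefore choose knots $J_1,J_2,\dots$ among the $K_{\varepsilon k}$ whose double branched covers $N_i$ satisfy
$$\infty>r_0(N_1)>r_0(N_2)>\cdots,\qquad r_0(-N_i)=\infty.$$
Their traces are diffeomorphic by Lemma~\ref{same}.

For independence we argue as in \cite{NST}. Suppose $c_1J_1+\dots+c_lJ_l=0$ in the concordance group, with $c_l>0$. Then $J_l$ is concordant to a connected sum $J$ of $c_l-1$ copies of $-J_l$ and of copies of $\pm J_i$ with $i<l$. The double branched cover of a concordance is a rational homology cobordism. So the double branched cover of $J$ has the same value of $r_0$ as $N_l$, by Theorem~\ref{nst}(1). But by Theorem~\ref{nst}(2) its value is strictly larger than $r_0(N_l)$. This is a contradiction.
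\end{proof}

\section{Relationship with annulus twists}

The following remarks are not used in the proofs.

\begin{remark}
In both families, $b$ meets the support of the twisting only away from $T_y$. So the twisting can be read as Osoinach's annulus twist \cite{Os} along $\{\theta=\frac34\}$ with a neighborhood of $T_y$ removed. The framing of this annulus in $S^3$ is determined by the framing of $a$.

When that framing is $-1$, Lemma~\ref{same} shows that the trace does not change, in agreement with \cite{AJOT}. This is the case $s=0$, where the right side of \eqref{growth} is independent of $n$. Theorem~\ref{thm1} shows that other framings can produce infinitely many smooth structures.
\end{remark}

\begin{remark}
The auxiliary manifolds $Z_n$ in Proposition~\ref{probe} have $b_2=2$ and are close relatives of the fillings in \cite{AY}. The additional point here is that admissibility leaves $b$ free to be knotted between its two ends on $T_y$. This freedom makes $Y$ hyperbolic while the cancellation persists for every $n$, and so the third 2-handle can be discarded.

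Ozbagci \cite{Oz} recently used an infinite order contactomorphism of the unit cotangent bundle of the Klein bottle in a similar way. The resulting Stein fillings are pairwise non-homeomorphic.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AJOT} T. Abe, I. D. Jong, Y. Omae and M. Takeuchi, {\it Annulus twist and diffeomorphic 4-manifolds}, Math. Proc. Cambridge Philos. Soc. 155 (2013).
\bibitem{AT} T. Abe and K. Tagami, {\it Fibered knots with the same 0-surgery and the slice-ribbon conjecture}, Math. Res. Lett. 23 (2016).
\bibitem{A} S. Akbulut, {\it An exotic 4-manifold}, J. Differential Geom. 33 (1991).
\bibitem{AR} S. Akbulut and D. Ruberman, {\it Absolutely exotic compact 4-manifolds}, Comment. Math. Helv. 91 (2016).
\bibitem{AY} S. Akbulut and K. Yasui, {\it Infinitely many small exotic Stein fillings}, J. Symplectic Geom. 12 (2014).
\bibitem{Bo} S. Boyer, {\it Simply-connected 4-manifolds with a given boundary}, Trans. Amer. Math. Soc. 298 (1986).
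\bibitem{CEK} R. Casals, J. Etnyre and M. Kegel, {\it Stein traces and characterizing slopes}, Math. Ann. 389 (2024).
\bibitem{CE} K. Cieliebak and Y. Eliashberg, {\it From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.
\bibitem{EP} Y. Eliashberg and L. Polterovich, {\it New applications of Luttinger's surgery}, Comment. Math. Helv. 69 (1994).
\bibitem{G1} R. Gompf, {\it Nuclei of elliptic surfaces}, Topology 30 (1991).
\bibitem{G2} R. Gompf, {\it Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998).
\bibitem{G3} R. Gompf, {\it Infinite order corks}, Geom. Topol. 21 (2017).
\bibitem{G4} R. Gompf, {\it Infinite order corks via handle diagrams}, Algebr. Geom. Topol. 17 (2017).
\bibitem{HMP} K. Hayden, T. Mark and L. Piccirillo, {\it Exotic Mazur manifolds and knot trace invariants}, Adv. Math. 391 (2021).
\bibitem{HK} M. Hedden and P. Kirk, {\it Instantons, concordance, and Whitehead doubling}, J. Differential Geom. 91 (2012).
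\bibitem{K} R. Kirby (ed.), {\it Problems in low-dimensional topology}, AMS/IP Stud. Adv. Math. 2.2, 1997.
\bibitem{LT} Y. Li and M. Tange, {\it Smoothly non-isotopic Lagrangian disk fillings of Legendrian knots}, arXiv:1903.04731.
\bibitem{LM} P. Lisca and G. Mati\'c, {\it Stein 4-manifolds with boundary and contact structures}, Topology Appl. 88 (1998).
\bibitem{MaP} C. Manolescu and L. Piccirillo, {\it From zero surgeries to candidates for exotic definite 4-manifolds}, J. Lond. Math. Soc. 108 (2023).
\bibitem{MiP} A. N. Miller and L. Piccirillo, {\it Knot traces and concordance}, J. Topol. 11 (2018).
\bibitem{My} R. Myers, {\it Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. 49 (1993).
\bibitem{NST} Y. Nozaki, K. Sato and M. Taniguchi, {\it Filtered instanton Floer homology and the homology cobordism group}, J. Eur. Math. Soc. 26 (2024).
\bibitem{Os} J. Osoinach, {\it Manifolds obtained by surgery on an infinite number of knots in $S^3$}, Topology 45 (2006).
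\bibitem{Oz} B. Ozbagci, {\it Legendrian surgery on the unit cotangent bundle of the Klein bottle and infinitely many Stein fillings}, arXiv:2611.19217.
\bibitem{RW} Q. Ren and M. Willis, {\it Khovanov homology and exotic 4-manifolds}, arXiv:2402.10452.
\bibitem{Te} Y. Teng, {\it Infinite order corks that admit Stein structures}, arXiv:2608.17462.
\bibitem{Th} W. Thurston, {\it Three-dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. 6 (1982).
\bibitem{W} F. Waldhausen, {\it On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968).
\bibitem{Y} K. Yasui, {\it Corks, exotic 4-manifolds and knot concordance}, arXiv:1505.02551.
\end{thebibliography}

\end{document}
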